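\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathbb U}
\newcommand{\e}{\mathbf e}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Minimal diffeomorphisms with exponential growth]{Construction of minimal diffeomorphisms with exponential growth in cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct minimal $C^\infty$ diffeomorphisms of closed manifolds whose action on cohomology has eigenvalues off the unit circle, and we determine, in every degree, exactly which eigenvalues can occur. For every finite $r$, we also obtain minimal $C^r$ diffeomorphisms of tori whose linear part is not quasi-unipotent.
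\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the action of minimal diffeomorphisms on cohomology. A continuous self-map of a compact metric space is called minimal when all its forward orbits are dense. For a homeomorphism, it is equivalent to ask that all full orbits be dense. One would like to know which manifolds carry minimal maps, and which homotopy classes contain them.

Much is known in low dimensions. A minimal map of the circle is conjugate to a rotation \cite{AK}, and the only connected surfaces with minimal maps are the torus and the Klein bottle \cite{BOT}. Both carry non-invertible minimal skew products. This was shown in \cite{KST} for the torus and by \v Sotola and Trofimchuk \cite{ST} for the Klein bottle; see \cite{BK} for higher dimensions. Fathi and Herman \cite{FH} found minimal diffeomorphisms on all closed connected manifolds with a locally free circle action. Minimality is also compatible with positive entropy, as shown by Rees \cite{Re} for homeomorphisms of $\T^2$ and by Herman \cite{He} for analytic diffeomorphisms of a 4-manifold.

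In all these examples, the eigenvalues on cohomology have modulus one. In particular, the entropy in \cite{He,Re} can be removed by an isotopy. Dos Santos and Urz\'ua-Luz \cite{SU} proved that the linear part of a minimal homeomorphism of $\T^n$ is quasi-unipotent (its eigenvalues are roots of unity) when $n\le4$, and left open the case $n\ge5$. We know of no earlier minimal diffeomorphism, on any manifold, with an eigenvalue off the unit circle. There is a real obstacle here: such an eigenvalue forces exponential expansion, and along a uniformly expanded direction one can find orbits that never enter a given small ball. Our main result shows that smoothness nevertheless imposes no restriction on the eigenvalues, and it says which ones occur.

\begin{theorem}\label{main}
Let $k\ge1$, and let $P\in\Z[t]$ be monic and non-constant. The following are equivalent.
\begin{enumerate}
\item[(a)] There is a minimal homeomorphism $f$ of a closed connected manifold $M$ such that $P$ divides the characteristic polynomial of $f^*$ on $H^k(M;\R)$.
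\item[(b)] There is a minimal $C^\infty$ diffeomorphism with this property.
\item[(c)] $P(0)=\pm1$ and, if $k=1$, every irreducible factor of $P$ has a root of modulus one.
\end{enumerate}
\end{theorem}

Thus every algebraic unit is an eigenvalue of a smooth minimal diffeomorphism on $H^2$, and every Salem number is one on $H^1$. The entropy of these diffeomorphisms is forced by their homotopy class. It is positive for all $C^\infty$ maps in the class by Yomdin's theorem \cite{Y}, and in the second case for all continuous maps by Manning's \cite{Ma}. For $k\ge2$, Theorem \ref{main} follows from a more general statement.

\begin{theorem}\label{second}
Let $g$ be any $C^\infty$ diffeomorphism of a closed connected manifold $N$. There is a minimal $C^\infty$ diffeomorphism $f$ of a closed connected manifold $M$ of dimension $\dim N+4$ such that, for every $k$, the characteristic polynomial of $g^*$ on $H^k(N;\R)$ divides that of $f^*$ on $H^{k+1}(M;\R)$. If $g$ preserves a smooth volume, then so does $f$.
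\end{theorem}

For example, some closed 6-manifold has a minimal volume-preserving $C^\infty$ diffeomorphism with the eigenvalue $(3+\sqrt5)/2$ on $H^2$. The manifolds in these two theorems are twisted bundles. On tori we obtain every finite order of smoothness.

\begin{theorem}\label{tori}
Let $A\in GL(d,\Z)$ be diagonalizable over $\C$, and suppose that every irreducible factor of its characteristic polynomial has a root of modulus one. Then for every finite $r\ge1$ the torus $\T^{5d+2}$ has a minimal $C^r$ diffeomorphism with linear part $A\oplus I$.
\end{theorem}

The companion matrix of the Salem polynomial $t^4-t^3-t^2-t+1$ shows that the result of \cite{SU} fails in high dimensions, even for $C^r$ diffeomorphisms.

The three theorems are proved in the next section. We use the approximation by conjugation of Anosov and Katok \cite{AnK}, in the Baire category form of \cite{FH,GW}. The base of our skew products is a minimal, non-uniquely ergodic map of $\T^2$ of the kind found by Furstenberg \cite{Fu}. That minimality can be reconciled with expansion by making the expansion non-uniform goes back to \cite{He}.

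Two devices are added to this scheme. The first is a flat bundle over a surface of genus two in which one trip around a certain loop undoes the fibre map. An orbit that circles this loop at the right speed sees the hyperbolic dynamics stand still, and can then be steered at leisure. A coordinate that is visible in $H^1$ cannot be stopped in this way. The second device is to copy that coordinate, run the copy ahead, and steer by the future position read from the copy. These steps are afterwards undone exactly, much as in Bennett's reversible computation \cite{Be}.

\section{Proof of the main theorems}

Our examples are limits of conjugates of simple skew products, which we describe first. Put $\T=\R/\Z$. Let $E$ be a closed manifold with a diffeomorphism $F$ and two flows $\varphi^t,\psi^t$, all of class $C^\infty$ and commuting with each other. We write
$$\Phi^{(u_1,u_2)}=\varphi^{u_1}\psi^{u_2},\qquad \e=(-1,0),\qquad S=\Phi^{\e}F=\varphi^{-1}F,$$
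and $M=\T^2\times E$. Constants $K\ge6$ and $r\in\{1,2,\dots,\infty\}$ are fixed. Unless stated otherwise, convergence is in $\mathrm{Diff}^r(M)$, and all conjugacies and isotopies are $C^\infty$.

A \emph{profile} is a smooth function $a:\T\to\R^2$ such that
\begin{enumerate}
\item[(P1)] $a(0)=0$ and $a(s+1/2)=\e-a(s)$ for all $s$;
\item[(P2)] $a$ is constant near each of the six points $j/6$;
\item[(P3)] $[-K,K]^2$ lies in the interior of the convex hull of the values $a(j/6)$.
\end{enumerate}
Profiles exist: take $a(1/6)=(L,0)$ and $a(1/3)=(0,L)$ with $L$ large. A \emph{model} is a map
$$f_{\alpha,a}(\theta,s,z)=(\theta+\alpha,\ s,\ \Phi^{a(s)}Fz),$$
where $\alpha\in\Q$ and $a$ is a profile. Its fibre map is $F$ for $s$ near $0$, and $S$ for $s$ near $1/2$. Every model is isotopic to $\id\times F$. Let $\mathcal C$ be the set of all conjugates of models.

Write $O_f(U)=\bigcup_{n\in\Z}f^n(U)$. A compact set $X\subset M$ is \emph{sufficient for} a model $f$ if, for every open $U\supset X$, the map $f$ is a limit of maps $f'\in\mathcal C$ with $O_{f'}(U)=M$. A compact set $Y\subset E$ is \emph{sufficient} if $\{(0,s)\}\times Y$ is sufficient for every model and every $s\in\T$. The plan is to show that smaller and smaller sets are sufficient.

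\begin{lemma}\label{baire}
If every point of $E$ is sufficient, then $\id\times F$ is isotopic to a minimal $C^r$ diffeomorphism belonging to the closure of $\mathcal C$.
\end{lemma}

\begin{proof}
Rotations of $\theta$ commute with the models, so every point of $M$ is sufficient for every model. Let $U\ne\emptyset$ be open. The condition $O_{f'}(U)=M$ is open in $f'$, because $M$ is compact. It is dense in $\overline{\mathcal C}$: to approximate $HfH^{-1}$, apply the hypothesis to the model $f$ and a point of $H^{-1}U$. Let $U$ run through a countable base. By Baire's theorem, minimal diffeomorphisms are dense in $\overline{\mathcal C}$, and those close to a model are isotopic to it.
\end{proof}

\begin{lemma}\label{transfer}
Let $f$ be a model and let $X\subset M$ be compact. Suppose that for every open $U\supset X$ there are diffeomorphisms $H_j$, models $f_j$, and compact sets $X_j$ sufficient for $f_j$, such that
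$$H_jf_jH_j^{-1}\to f,\qquad X_j\subset O_{f_j}(H_j^{-1}U).$$
Then $X$ is sufficient for $f$.
\end{lemma}

\begin{proof}
Choose an open $U_j\supset X_j$ with $\overline{U_j}\subset O_{f_j}(H_j^{-1}U)$. By compactness, this inclusion persists when $f_j$ is replaced by a nearby map $f'$. We can take $f'\in\mathcal C$ arbitrarily close to $f_j$ with $O_{f'}(U_j)=M$. Then every orbit of $H_jf'H_j^{-1}$ meets $U$.
\end{proof}

The first way to perturb a model is to move $s$ slowly around the circle.

\begin{lemma}\label{turn}
Let $a$ be a profile, $I$ a compact interval, and $c\in[-K,K]^2$. There is a smooth $\sigma:I\to[0,1]$, equal to $0$ near the left end of $I$ and to $1$ near the right end, such that the function
$$s\mapsto\frac1{|I|}\int_Ia(s+\sigma(\theta))\,d\theta$$
is constant near each point $j/6$ and equals $c$ near $1/2$.
\end{lemma}

\begin{proof}
Choose $\delta\in(0,1/24)$ such that $a$ is constant on the $2\delta$-neighbourhood of each $j/6$. By (P3),
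$$c=\eta\,\e/2+\sum_{j=0}^5\eta_j\,a(1/2+j/6)$$
for some positive numbers $\eta,\eta_0,\dots,\eta_5$ with sum one. Let $\sigma$ be non-decreasing, with slope $1/(\eta|I|)$ whenever its distance from $\frac16\Z$ is at least $\delta$. Let it spend the total time $(2\delta\eta+\eta_j)|I|$ within $\delta$ of $j/6$ modulo $1$. These times, together with the time spent elsewhere, add up to $|I|$. By (P1), $\int_\T a=\e/2$. So for $s$ within $\delta$ of $i/6$, the average in question is $\eta\,\e/2+\sum_j\eta_ja((i+j)/6)$.
\end{proof}

We call such a $\sigma$ a \emph{turn on $I$ with mean $c$}. Let $f=f_{\alpha,a}$ be a model, and let $q\ge1$ be an integer with $q\alpha\in\Z$. A \emph{schedule} is a smooth map $\sigma:\T\to\T$ of period $1/q$ such that
$$\bar a(s)=\int_\T a(s+\sigma(\theta))\,d\theta$$
is again a profile. Suppose that on $[0,1/q]$ the map $\sigma$ consists of turns on non-overlapping intervals $I_j$ with means $c_j$, and vanishes modulo $1$ elsewhere. Then $\sigma$ is a schedule provided that
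\begin{equation}\label{sched}
\sum_j|I_j|(c_j-\e)=0\quad\text{and}\quad q\sum_j|I_j|\ \text{ is small enough, depending on $a$.}
\end{equation}
Indeed, the symmetry in (P1) passes to $\bar a$, and the first condition gives $\bar a(1/2)=\e$, hence $\bar a(0)=0$. Lemma \ref{turn} gives (P2). The second condition makes $\bar a$ uniformly close to $a$, which gives (P3). In particular, a single short turn with mean $\e$ defines a schedule that maps every interval of length $1/q$ onto $\T$.

Given a schedule, put
$$w(\theta,s)=\int_0^\theta\big(a(s+\sigma(t))-\e\big)\,dt,\qquad u(\theta,s)=w(\theta,s)-\theta\,(\bar a(s)-\e).$$
The function $u$ has period $1/q$ in $\theta$ and vanishes at $\theta=0$. For rational $\beta>0$ define
$$R_\sigma(\theta,s,z)=(\theta,s+\sigma(\theta),z),\qquad L_\beta(\theta,s,z)=(\theta,s,\Phi^{u(\theta,s)/\beta}z),$$
and $f_\beta=L_\beta f_{\alpha+\beta,\bar a}L_\beta^{-1}$. A direct computation gives
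\begin{equation}\label{iter}
f_\beta^n(\theta,s,z)=\big(\theta+n(\alpha+\beta),\ s,\ \Phi^{(w(\theta+n\beta,s)-w(\theta,s))/\beta}S^nz\big).
\end{equation}
As $\beta\to0$, the map $f_\beta$ therefore tends in $C^\infty$ to $(\theta+\alpha,s,\Phi^{a(s+\sigma(\theta))}Fz)$, which is $R_\sigma^{-1}fR_\sigma$. Thus
\begin{equation}\label{conv}
(R_\sigma L_\beta)\,f_{\alpha+\beta,\bar a}\,(R_\sigma L_\beta)^{-1}=R_\sigma f_\beta R_\sigma^{-1}\to f\qquad(\beta\to0).
\end{equation}

\begin{lemma}\label{switch}
{\rm(i)} Let $s_1\in\T$. If $\{(0,s_1)\}\times Y$ is sufficient for every model, then $Y$ is sufficient.

{\rm(ii)} The whole manifold $E$ is sufficient.
\end{lemma}

\begin{proof}
(i) Let a model and $s_2\in\T$ be given. Take a surjective schedule and translate it in $\theta$ so that $\sigma(0)=s_2-s_1$. Then $R_\sigma L_\beta(0,s_1,z)=(0,s_2,z)$. Now apply \eqref{conv} and Lemma \ref{transfer}.

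(ii) A neighbourhood $U$ of $\{(0,s)\}\times E$ contains $W\times E$, where $W\subset\T^2$ is an open rectangle. Take $q$ so large that $W$ is wider than $1/q$, and a schedule that maps every interval of length $1/q$ onto $\T$. The open set $\{(\theta,s):(\theta,s+\sigma(\theta))\in W\}$ meets every circle $\T\times\{s\}$. By compactness, it contains an arc of some fixed length in each of them. When $q\beta$ is smaller than this length, every orbit of $f_{\alpha+\beta,\bar a}$ meets $(R_\sigma L_\beta)^{-1}U$. We conclude by \eqref{conv}.
\end{proof}

The second way to perturb a model uses the symmetries of its fibre maps. Let $Z$ be either $F$ or $S$. Denote by $\mathcal Z(Z)$ the set of maps $h=h_1$, where $h_t$ is an isotopy of $E$ that starts at the identity and commutes with $Z$ for all $t$. We call a compact set $Y\subset E$ \emph{$Z$-recurrent} if, for every neighbourhood $V$ of $Y$ and every $q\ge1$, there is an open $V'\supset Y$ such that the set $\{n\in q\Z:Z^nV\supset V'\}$ meets all sufficiently long intervals. This holds, for instance, when $Y$ has arbitrarily small invariant neighbourhoods.

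\begin{lemma}\label{gates}
{\rm(i)} If $h\in\mathcal Z(Z)$ and $h(Y)$ is sufficient, then $Y$ is sufficient.

{\rm(ii)} If $Y$ is $Z$-recurrent and $\bigcup_{h\in\mathcal Z(Z)}h(Y)$ contains a sufficient set $Y'$, then $Y$ is sufficient.
\end{lemma}

\begin{proof}
Put $s_*=0$ if $Z=F$, and $s_*=1/2$ if $Z=S$. By Lemma \ref{switch}(i), we only need to consider $\{(0,s_*)\}\times Y$. Fix a model $f=f_{\alpha,a}$ and $q$ with $q\alpha\in\Z$. Let $\chi:\T\to[0,1]$ be a bump function with $\chi(s_*)=1$, supported where $a=a(s_*)$.

(i) The diffeomorphism $(\theta,s,z)\mapsto(\theta,s,h_{\chi(s)}z)$ commutes with $f$ and carries $\{(0,s_*)\}\times Y$ onto $\{(0,s_*)\}\times h(Y)$.

(ii) A neighbourhood $U$ of $\{(0,s_*)\}\times Y$ contains $[0,\ell]\times\{s_*\}\times V$, where $0<\ell<1/q$ and $V$ is a neighbourhood of $Y$. Take $V'$ as in the definition of recurrence, and finitely many $h^i\in\mathcal Z(Z)$ with $Y'\subset\bigcup_ih^i(V')$. Choose disjoint intervals $I_i\subset(0,\ell)$, and bump functions $\tau_i$ supported in $I_i$ and equal to $1$ on a subinterval $I_i'$. Put
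$$H(\theta,s,z)=\big(\theta,s,(h^i_{\tau_i(\theta)\chi(s)})^{-1}z\big)\qquad\text{for }\theta\in I_i.$$
Extend $H$ with period $1/q$ in $\theta$, and by the identity elsewhere. Then $H$ commutes with $f$, so $Hf_{\alpha+\beta,a}H^{-1}\to f$ as $\beta\to0$.

The set $H^{-1}U$ contains $I_i'\times\{s_*\}\times h^i(V)$. For small $\beta$ and each $i$, there is $n\in q\Z$ with $-n\beta\in I_i'$ and $Z^nV\supset V'$. The map $f_{\alpha+\beta,a}^n$ carries $\{(-n\beta,s_*)\}\times h^i(V)$ onto $\{(0,s_*)\}\times h^i(Z^nV)$. Hence the orbit of $H^{-1}U$ under $f_{\alpha+\beta,a}$ contains $\{(0,s_*)\}\times Y'$, and Lemma \ref{transfer} applies.
\end{proof}

We now specify $E$. Let $\Sigma$ be the closed oriented surface of genus two, with base point $b_0$ and standard generators $\mathfrak a_1,\mathfrak b_1,\mathfrak a_2,\mathfrak b_2$ of its fundamental group. Killing $\mathfrak b_1$ and $\mathfrak b_2$ leaves a free group. So, given two diffeomorphisms $D,C$ of a closed connected manifold $N$, there is a flat bundle $E\to\Sigma$ with fibre $N$ whose holonomy is $D$ along $\mathfrak a_1$, is $C$ along $\mathfrak a_2$, and is trivial along $\mathfrak b_1,\mathfrak b_2$.

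Let $g$ be a diffeomorphism of $N$ commuting with $D$ and $C$. It defines a diffeomorphism $F$ of $E$ that covers the identity and equals $g$ in flat charts. In the same way, a flow on $N$ commuting with $g,D,C$ defines $\psi$. Finally, take an area-preserving flow on $\Sigma$ which, on an annulus around the simple closed curve $\mathfrak a_1$, is a rotation of period one with $\mathfrak a_1$ as an orbit. Let $\varphi$ be its horizontal lift.

Fix a small disc $B\ni b_0$ in this annulus. We identify the part of $E$ over $B$ with $B\times N$ by the flat structure, and the fibre over $b_0$ with $N$. Then
$$S(b,z)=(b,D^{-1}gz)\qquad(b\in B,\ z\in N).$$
Let $\chi_B$ be a bump function supported in $B$ with $\chi_B(b_0)=1$. If $\kappa_t$ is an isotopy of $N$ that starts at the identity and commutes with $D^{-1}g$, then $(b,z)\mapsto(b,\kappa_{t\chi_B(b)}z)$ extends by the identity to an isotopy of $E$ commuting with $S$. We call it the \emph{localization} of $\kappa_t$.

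\begin{lemma}\label{bundle}
For this bundle, the following hold.
\begin{enumerate}
\item[(i)] The fibre $N$ is sufficient.
\item[(ii)] If $Y\subset N$ is sufficient, then so is $C(Y)$.
\item[(iii)] If every point of $N$ is sufficient, then so is every point of $E$.
\item[(iv)] If $D=g$, then every point of $E$ is sufficient.
\end{enumerate}
\end{lemma}

\begin{proof}
Horizontal lifts of isotopies of $\Sigma$ commute with $F$, and they carry $N$ onto any given fibre. Since $N$ has arbitrarily small $F$-invariant neighbourhoods, (i) follows from Lemmas \ref{switch}(ii) and \ref{gates}(ii). Pushing $b_0$ backwards along $\mathfrak a_2$ gives a lift equal to $C^{-1}$ on $N$. So (ii) and (iii) follow from Lemma \ref{gates}(i).

If $D=g$, then $S$ is the identity over $B$. Every point of $N$ is therefore $S$-recurrent, and localizations act transitively on $N$. Now (iv) follows from (i), Lemma \ref{gates}(ii) and (iii).
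\end{proof}

This is all that Theorem \ref{second} needs. For the first cohomology, fix a matrix $A$ as in Theorem \ref{tori}. Distances on tori are measured in the maximum norm. Let $\rho\ge2$ bound the corresponding operator norms of $A$ and $A^{-1}$. From now on we assume
\begin{equation}\label{bigK}
K>24\,d(d+1)\log\rho .
\end{equation}

Let $\U=\{\zeta\in\C^d:|\zeta_1|=\dots=|\zeta_d|=1\}$, acting on $\C^d$ coordinatewise. Choose eigenvectors $p_1,\dots,p_d$ of $A$, with repetitions allowed, that span the sum of the eigenspaces with eigenvalues of modulus one. Let $\lambda\in\U$ be the list of their eigenvalues, and put $\iota(v)=\operatorname{Re}\sum_jv_jp_j$. Then
$$A\,\iota(v)=\iota(\lambda v)\qquad(v\in\C^d).$$
The image of $\iota$ is dense in $\T^d$. Indeed, an integer covector that vanishes on it vanishes on all $p_j$. By Galois conjugation it vanishes on every eigenspace of $A$, so it is zero.

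We also use two flows on $\T$: the flow $\psi_0^t$ of the vector field $\sin(4\pi\xi)/(4\pi)$, and the flow $\omega^t$ of $\cos^2(2\pi\xi)/(2\pi)$. Both preserve the arc $(-1/4,1/4)$. In the coordinate $\tan2\pi\xi$ on this arc, $\psi_0^t$ is multiplication by $\exp t$, and $\omega^t$ is translation by $t$.

For an integer $m\ge2$, let $\mathcal W\subset\T^d$ be the set of points having a coordinate in $\frac1{2m}\Z$. It divides $\T^d$ into closed cubes of side $1/(2m)$, which we call cells.

\begin{lemma}\label{walls}
Fix $m$ and $\epsilon>0$. For all large $n$, and all integers $0\le t_0,\dots,t_d\le6(d+1)n$, there are $\gamma_0,\dots,\gamma_d\in[0,\epsilon]^d$ such that every $x\in\T^d$ satisfies
$$\dist(A^{t_i}x+\gamma_i,\mathcal W)\ge\exp(-Kn/4)\qquad\text{for some }i.$$
\end{lemma}

\begin{proof}
Put $\eta=\exp(-Kn/4)$ and $T=6(d+1)n$. Take an $\eta\rho^{-T}$-dense subset of $\T^d$ with at most $(2\rho^T/\eta)^d$ points. It is enough to obtain the inequality on this subset with $2\eta$ in place of $\eta$.

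Choose the $\gamma_i$ independently and uniformly at random. A given point fails for all $d+1$ indices with probability at most $(c\eta)^{d+1}$, where $c$ depends only on $d,m,\epsilon$. The expected number of failing points is thus at most $2^dc^{d+1}\rho^{dT}\eta$. This tends to zero by \eqref{bigK}.
\end{proof}

Now let $N=\T^d\times\U\times\T^d\times\T^d$, with coordinates $(x,\zeta,y,\xi)$, and define
\begin{equation}\label{gdc}
\begin{aligned}
g(x,\zeta,y,\xi)&=(Ax,\ \zeta,\ Ay,\ \xi),\\
D(x,\zeta,y,\xi)&=(x,\ \lambda^{-1}\zeta,\ Ay,\ \xi),\\
C(x,\zeta,y,\xi)&=(x,\ \zeta,\ y+x,\ \xi).
\end{aligned}
\end{equation}
Let $\psi$ act by $\psi_0$ on each coordinate of $\xi$. The commutation relations required above hold, and over $B$ the map $S$ acts on $N$ by $(x,\zeta,y,\xi)\mapsto(Ax,\lambda\zeta,y,\xi)$. So $x$ keeps moving, while $y$ stands still. The coordinate $y$ will hold a future value of $x$, and $\xi$ will decide in which cell this value lies.

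\begin{lemma}\label{core}
For the bundle defined by \eqref{gdc}, and for $r=\infty$, every point of $E$ is sufficient.
\end{lemma}

\begin{proof}
By Lemma \ref{bundle}(iii), it is enough to treat a point $z_*=(x_*,\zeta_*,y_*,\xi_*)$ of $N$. The set $Y=\T^d\times\{(\zeta_*,0,0)\}\subset N$ is $S$-recurrent, since the powers of $\lambda^q$ return near $1$ with bounded gaps. The translations of $(\zeta,y,\xi)$ commute with $D^{-1}g$, and the images of $Y$ under them fill $N$. By Lemmas \ref{bundle}(i) and \ref{gates}(ii), $Y$ is sufficient. By Lemma \ref{bundle}(ii), so is
$$\Delta=C(Y)=\{(x,\zeta_*,x,0):x\in\T^d\}.$$

Fix a model $f=f_{\alpha,a}$, an integer $q\ge1$ with $q\alpha\in\Z$, and a neighbourhood $U$ of $(0,1/2,z_*)$. It contains a set
$$[0,\ell]\times\{1/2\}\times\big(U_1\times\{\zeta_*\}\times U_2\big),$$
where $0<\ell<1/q$, and $U_1\subset\T^d$, $U_2\subset\T^{2d}$ are open and non-empty. We will find diffeomorphisms $H$ and models $f'$ such that $Hf'H^{-1}\to f$ and
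\begin{equation}\label{goal}
\{(0,1/2)\}\times\Delta\subset O_{f'}(H^{-1}U).
\end{equation}
By Lemmas \ref{transfer} and \ref{switch}(i), this will complete the proof.

\smallskip\noindent\emph{Step 1: the steering map.}
Since $\iota$ has dense image, we can choose $m\ge2$ so large that every cell $Q$ has a translate $Q+\iota(\zeta_*v_Q)$ inside $U_1$, with $v_Q\in\C^d$. Let $\varepsilon_Q\in\{\pm1/4\}^d$ record the signs of the functions $\sin2\pi my_j$ in the interior of $Q$. Different cells with the same signs are disjoint, so the sets $Q\times\{\varepsilon_Q\}$ are disjoint cubes in $\T^{2d}$.

There is therefore a smooth function $v:\T^{2d}\to\C^d$ equal to $v_Q$ near $Q\times\{\varepsilon_Q\}$. There is also an isotopy $\kappa_t$ of $\T^{2d}$ such that $\kappa_1$ carries all these cubes into $U_2$. By compactness, we can fix $\epsilon>0$ such that
\begin{equation}\label{tol}
y+\iota(\zeta_*v(y,\xi))\in U_1\quad\text{and}\quad\kappa_1(y,\xi)\in U_2
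\end{equation}
whenever $\dist(y,Q)\le\epsilon$ and $\dist(\xi,\varepsilon_Q)\le\epsilon$ for some cell $Q$. The isotopy
$$(x,\zeta,y,\xi)\mapsto\big(x+t\,\iota(\zeta v(y,\xi)),\ \zeta,\ \kappa_t(y,\xi)\big)$$
commutes with $D^{-1}g$. Let $G_t$ be its localization.

\smallskip\noindent\emph{Step 2: the schedule.}
Let $l>0$ be a small rational number. For $0\le i\le d$, divide the block $[6il,6(i+1)l]$ into consecutive intervals $I_{i,1},\dots,I_{i,6}$ of length $l$. Let $\theta_i=(6i+7/2)l$ be the midpoint of $I_{i,4}$. We place turns as follows:
\begin{itemize}
\item on $I_{i,1}$, with mean $\e+(7/2,0)$ if $i=0$ and $\e+(6,0)$ if $i>0$;
\item on $I_{i,3}$, with mean $\e+(0,K)$;
\item on $I_{i,5}$, with mean $\e-(0,K)$;
\item on an interval of length $\theta_d$ after the last block, with mean $\e-(1,0)$.
\end{itemize}
For small $l$, all these intervals lie in $[0,\ell]$ and \eqref{sched} holds. We fix such an $l$ and the resulting schedule $\sigma$. By Lemma \ref{turn}, there is an interval $J$ around $1/2$ such that, for $s\in J$,
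\begin{equation}\label{levels}
w(\theta,s)=(\theta_i,0)\ \text{ on }I_{i,2}\cup I_{i,6},\qquad w(\theta,s)=(\theta_i,Kl)\ \text{ on }I_{i,4}.
\end{equation}

Let $n$ be a large multiple of $2q$. It is the only parameter that will tend to infinity. Put
$$\beta=l/n,\qquad t_i=\theta_i/\beta=(6i+7/2)n\in q\Z,\qquad\mu=\exp(-Kn/2),$$
and take $\gamma_0,\dots,\gamma_d$ from Lemma \ref{walls}.

\smallskip\noindent\emph{Step 3: the conjugacy.}
Consider the isotopy of $N$ that moves each $\xi_j$ along the flow $\omega$ for the time
$$t\,\mu\,\sin2\pi m(y_j+\gamma_{i,j}),$$
and leaves the other coordinates unchanged. It commutes with $D^{-1}g$. Let $\Lambda^i_t$ be its localization.

Choose a bump function $\chi(s)$ supported in $J$ with $\chi(1/2)=1$. In each block choose two bump functions of $\theta$, independent of $n$. The first, $\tau$, is supported in the interior of $I_{i,2}\cup\dots\cup I_{i,6}$ and equals $1$ near $I_{i,3}\cup I_{i,4}\cup I_{i,5}$. The second, $\tau'$, is supported in the interior of $I_{i,4}$ and equals $1$ at $\theta_i$. For $\theta$ in the $i$-th block, and with $s$ omitted from the notation, put
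$$G(\theta)=G_{\chi(s)\tau'(\theta)},\qquad\Lambda(\theta)=\Lambda^i_{\chi(s)\tau(\theta)},\qquad\Omega(\theta)=\Phi^{(w(\theta,s)-(\theta_i,0))/\beta},$$
\begin{equation}\label{gamma}
\Gamma(\theta,s,z)=\big(\theta,\ s,\ G(\theta)\,\Omega(\theta)\,\Lambda(\theta)\,\Omega(\theta)^{-1}z\big).
\end{equation}
This is the identity near the ends of the blocks. We extend all these families with period $1/q$, and by the identity elsewhere. Then $\Gamma$ is a smooth diffeomorphism of $M$.

We claim that $\Gamma f_\beta\Gamma^{-1}$ is close to $f_\beta$. Write $\theta'=\theta+\alpha+\beta$. The two maps agree over $(\theta,s)$ unless $s\in J$ and both $\theta$ and $\theta+\beta$ lie in one block modulo $1/q$. In that case, by \eqref{iter}, the fibre map of $f_\beta$ is $\Omega(\theta')\Omega(\theta)^{-1}S$. The fibre map of $\Gamma f_\beta\Gamma^{-1}$ is therefore
\begin{equation}\label{fibre}
G(\theta')\,\Omega(\theta')\,\big[\Lambda(\theta')\,S\,\Lambda(\theta)^{-1}\big]\,\Omega(\theta)^{-1}G(\theta)^{-1}.
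\end{equation}
Recall that $S$ commutes with $G$, $\Lambda$ and $\Omega$. For small $\beta$ there are three possibilities.
\begin{itemize}
\item If $\tau$ is not constant on $[\theta,\theta+\beta]$, this interval lies in $I_{i,2}$ or $I_{i,6}$. There $G$ and $\Omega$ are the identity, by \eqref{levels}. So \eqref{fibre} equals $\Lambda(\theta')\Lambda(\theta)^{-1}S$, and the fibre map of $f_\beta$ is $S$.
\item If $\tau'$ does not vanish identically on $[\theta,\theta+\beta]$, this interval lies in $I_{i,4}$. There $\Lambda$ and $\Omega$ do not depend on $\theta$. So \eqref{fibre} equals $G(\theta')G(\theta)^{-1}S$, and again the fibre map of $f_\beta$ is $S$.
\item Otherwise \eqref{fibre} is the fibre map of $f_\beta$.
\end{itemize}
Hence $\Gamma f_\beta\Gamma^{-1}=\Theta f_\beta$, where $\Theta$ acts on the fibre over $(\theta',s)$ by
$$G(\theta')G(\theta)^{-1}\Lambda(\theta')\Lambda(\theta)^{-1}.$$
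The family $G$ is independent of $n$ and has period $1/q$. The family $\Lambda$ tends to the identity in $C^\infty$, whatever the $\gamma_i$ are. So $\Theta\to\id$ in $C^\infty$. With
$$H=R_\sigma\Gamma L_\beta,\qquad f'=f_{\alpha+\beta,\bar a},$$
it follows from \eqref{conv} that $Hf'H^{-1}\to f$ as $n\to\infty$.

\smallskip\noindent\emph{Step 4: the orbits of $\Delta$.}
Let $z=(x_0,\zeta_*,x_0,0)\in\Delta$. Choose $i$ for $x_0$ as in Lemma \ref{walls}, and put $x=A^{t_i}x_0$. By \eqref{iter} and \eqref{levels},
$$f_\beta^{t_i}(0,1/2,z)=(\theta_i,1/2,\Phi^{(t_i,Kn)}S^{t_i}z)=(\theta_i,1/2,\psi^{Kn}F^{t_i}z),$$
and $F^{t_i}z=(x,\zeta_*,x,0)$. Moreover, $L_\beta$ is the identity at $\theta=0$, the map $R_\sigma$ is the identity at $\theta=\theta_i$, and $\Omega(\theta_i)=\psi^{Kn}$. Consequently
$$H(f')^{t_i}(0,1/2,z)=\big(\theta_i,1/2,G_1\psi^{Kn}\Lambda^i_1(x,\zeta_*,x,0)\big)=\big(\theta_i,1/2,G_1(x,\zeta_*,x,\xi)\big),$$
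where $\xi\in(-1/4,1/4)^d$ is given by
\begin{equation}\label{xi}
\tan2\pi\xi_j=\exp(Kn/2)\,\sin2\pi m(x_j+\gamma_{i,j}).
\end{equation}

Let $Q$ be the cell containing $x+\gamma_i$, so that $\dist(x,Q)\le\epsilon$. By the choice of $i$, the right-hand side of \eqref{xi} has modulus at least $\exp(Kn/4)$, and its sign is that of the $j$-th coordinate of $\varepsilon_Q$. So $\dist(\xi,\varepsilon_Q)\le\epsilon$ for large $n$, uniformly in $x_0$. By \eqref{tol}, the point $G_1(x,\zeta_*,x,\xi)$ lies in $U_1\times\{\zeta_*\}\times U_2$. This proves \eqref{goal}.
\end{proof}

In finite regularity the flat bundle can be dispensed with. A future value of $x$ is a rapidly oscillating function of its present value, but a small enough amplitude compensates for $r$ derivatives. Let
$$E=\T^d\times\U\times\T^{2d}\times\T^d,$$
again with coordinates $(x,\zeta,y,\xi)$, and let
\begin{equation}\label{torusE}
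F(x,\zeta,y,\xi)=(Ax,\zeta,y,\xi),\qquad\varphi^t(x,\zeta,y,\xi)=(x,\lambda^{-t}\zeta,y,\xi).
\end{equation}
Here $\lambda^{-t}$ is defined by a fixed choice of arguments. Let $\psi$ act by $\psi_0$ on all $3d$ coordinates of $(y,\xi)$. As before, $S(x,\zeta,y,\xi)=(Ax,\lambda\zeta,y,\xi)$.

\begin{lemma}\label{finite}
Suppose that $r<\infty$ and that $K>4r\log\rho$, in addition to \eqref{bigK}. For the system \eqref{torusE}, every point of $E$ is sufficient.
\end{lemma}

\begin{proof}
We follow the proof of Lemma \ref{core}, without localizations. The set $Y=\T^d\times\{(\zeta_*,0,0)\}$ is sufficient by Lemmas \ref{switch}(ii) and \ref{gates}(ii). It takes the place of $\Delta$.

Define an embedding $\jmath:\T^d\to\T^{2d}$ by
$$\jmath(x)=\big(\omega^{\cos2\pi x_j}(0),\ \omega^{\sin2\pi x_j}(0)\big)_{j=1}^d .$$
In Step 1, use the disjoint cubes $\jmath(Q)\times\{\varepsilon_Q\}\subset\T^{3d}$. This gives an isotopy $G_t$ commuting with $S$, and $\epsilon>0$, such that
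$$G_1(x,\zeta_*,\jmath(x),\xi)\in U_1\times\{\zeta_*\}\times U_2$$
whenever $\dist(x,Q)\le\epsilon$ and $\dist(\xi,\varepsilon_Q)\le\epsilon$. Step 2 is unchanged, and so are the families $G(\theta)$ and $\Omega(\theta)$.

Let $\Lambda^i_t$ now move the $j$-th pair of coordinates of $y$, and the coordinate $\xi_j$, along $\omega$ for the respective times
$$t\mu^2\cos2\pi x_j,\qquad t\mu^2\sin2\pi x_j,\qquad t\mu\sin2\pi m(x_j+\gamma_{i,j}).$$
This map does not commute with $S$, so we transport it along a tower. The arcs $\nu(\alpha+\beta)+(-\beta/2,\beta/2)$, for integers $0\le\nu\le6(d+1)n$, are disjoint, because they are disjoint modulo $1/q$. Let $\chi_0$ be a fixed bump function supported in $(-1/2,1/2)$ with $\chi_0(0)=1$. If $\theta=\nu(\alpha+\beta)+\vartheta$ with $|\vartheta|<\beta/2$ and $|\nu-t_i|\le2n$, put
$$\Lambda(\theta)=S^{\nu-t_i}\,\Lambda^i_{\chi(s)\chi_0(\vartheta/\beta)}\,S^{t_i-\nu}.$$
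For all other $\theta\in\T$, put $\Lambda(\theta)=\id$. Define $\Gamma$ by \eqref{gamma}. Formula \eqref{fibre} remains valid.

The bracket in \eqref{fibre} equals $S$, except on entering the level $\nu=t_i-2n$ and on leaving the level $\nu=t_i+2n$. Modulo $1/q$, these two levels lie at the midpoints of $I_{i,2}$ and $I_{i,6}$, where $G$ and $\Omega$ are the identity for $s\in J$. So \eqref{fibre} equals $\Lambda(\theta')S$ or $S\Lambda(\theta)^{-1}$ there, while the fibre map of $f_\beta$ is $S$.

On these two levels, $\Lambda$ moves the coordinates of $(y,\xi)$ along $\omega$. The times, as functions of $(\theta,s,x)$, have $C^r$ norm at most a constant multiple of
$$\mu\,(\rho^{2n}+n)^r.$$
This tends to zero, because $K>4r\log\rho$. The only other difference between $\Gamma f_\beta\Gamma^{-1}$ and $f_\beta$ is the factor $G(\theta')G(\theta)^{-1}$, which tends to the identity as before. Hence $Hf'H^{-1}\to f$ in $C^r$.

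Finally, for $z=(x_0,\zeta_*,0,0)$ and $x=A^{t_i}x_0$, the computation of Step 4 gives
$$H(f')^{t_i}(0,1/2,z)=\big(\theta_i,1/2,G_1(x,\zeta_*,\jmath(x),\xi)\big),$$
with $\xi$ as in \eqref{xi}. For the index $i$ provided by Lemma \ref{walls}, this point lies in $U$.
\end{proof}

It remains to see that the condition in degree one is necessary. The argument is standard; compare \cite{Fr,SU}.

\begin{lemma}\label{nec}
Let $f$ be a minimal homeomorphism of a closed connected manifold $M$. Then every irreducible factor of the characteristic polynomial of $f^*$ on $H^1(M;\R)$ has a root of modulus one.
\end{lemma}

\begin{proof}
Suppose that an irreducible factor $P_0$ has no such root. The kernel of $P_0(f^*)$ in $H^1(M;\Z)$ is a non-zero lattice, and $f^*$ restricts to an automorphism of it. A basis of this lattice gives a map $h_0:M\to\T^n$, not null-homotopic, such that $h_0f$ is homotopic to $A_0h_0$ for a hyperbolic matrix $A_0\in GL(n,\Z)$.

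The difference $A_0h_0-h_0f$ lifts to a continuous map $c:M\to\R^n$. The equation $u\circ f-A_0u=c$ has a continuous solution, given by geometric series on the stable and unstable subspaces of $A_0$. Then $h=h_0+u$ satisfies $hf=A_0h$. So $h(M)$ is a connected minimal set of the expansive homeomorphism $A_0$. By Ma\~n\'e's theorem \cite{Mn}, minimal sets of expansive homeomorphisms of compact metric spaces are zero-dimensional. Hence $h$ is constant, although it is homotopic to $h_0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Take the flat bundle with $D=g$ and $C=\id$, the trivial flow $\psi$, and $r=\infty$. By Lemmas \ref{bundle}(iv) and \ref{baire}, the map $\id\times F$ on $M=\T^2\times E$ is isotopic to a minimal $C^\infty$ diffeomorphism $f$.

Suppose that $g$ preserves a smooth volume. Together with the area of $\Sigma$, it defines a volume on $E$ preserved by $F$ and $\varphi$. The maps $R_\sigma$ and $L_\beta$ preserve the product volume on $M$. The isotopies in Lemma \ref{bundle} can be chosen to preserve volume as well, since volume-preserving isotopies act transitively on $\Sigma$ and on $N$. So the whole argument works when $\mathcal C$ is defined by volume-preserving conjugacies, and then $f$ preserves volume.

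In the Leray--Serre spectral sequence of $E\to\Sigma$, no non-zero differential begins or ends in the column $H^1(\Sigma;H^k(N;\C))$. This space is thus an $F^*$-invariant subquotient of $H^{k+1}(E;\C)$, on which $F$ acts through the action of $g^*$ on the coefficients. Each generalized eigenspace $W$ of $g^*$ is a direct summand of the local system. Since $\Sigma$ has Euler characteristic $-2$, we have $\dim H^1(\Sigma;W)\ge2\dim W$. So every eigenvalue of $g^*$ on $H^k(N)$ occurs on $H^{k+1}(E)\subset H^{k+1}(M)$, with at least the same multiplicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (b) implies (a). If (a) holds, then $P(0)=\pm1$, because $f^*$ is an automorphism of the integral lattice in $H^k(M;\R)$. Together with Lemma \ref{nec}, this gives (c).

Assume (c). Let $A\in GL(d,\Z)$ be the direct sum of the companion matrices of the irreducible factors of $P$, counted with multiplicity. It is diagonalizable over $\C$. If $k\ge2$, apply Theorem \ref{second} to $g=A\times\id$ on $\T^d\times\T^{k-2}$. The polynomial $P$ divides the characteristic polynomial of $g^*$ in degree $k-1$, so (b) follows.

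If $k=1$, use the bundle defined by \eqref{gdc}. By Lemmas \ref{core} and \ref{baire}, the map $\id\times F$ is isotopic to a minimal $C^\infty$ diffeomorphism $f$. The holonomy preserves the coordinate $x$, which therefore defines a map $x:M\to\T^d$ with $x\circ(\id\times F)=A\circ x$. This map is injective on $H^1$, since its restriction to a fibre $N$ is. Hence $P$ divides the characteristic polynomial of $f^*$ on $H^1(M;\R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}]
For the system \eqref{torusE}, the manifold $M=\T^2\times E$ is a torus of dimension $5d+2$. After reordering the coordinates, $\id\times F$ is the automorphism $A\oplus I$. Apply Lemmas \ref{finite} and \ref{baire}.
\end{proof}

\begin{remark}
In Lemma \ref{finite} the constant $K$ grows with $r$, so that construction does not give a $C^\infty$ diffeomorphism. In Lemma \ref{core} this loss is avoided by means of the holonomy maps $C$ and $D$, which are not available on a torus. Whether a minimal $C^\infty$ diffeomorphism of a torus must have quasi-unipotent linear part is not decided here. We have also made no attempt to minimize the dimensions.
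\end{remark}

\begin{thebibliography}{99}

\bibitem{AnK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. \textbf{23} (1970), 3--36.

\bibitem{AK} J. Auslander and Y. Katznelson, \emph{Continuous maps of the circle without periodic points}, Israel J. Math. \textbf{32} (1979), 375--381.

\bibitem{Be} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

\bibitem{BOT} A. Blokh, L. Oversteegen and E. D. Tymchatyn, \emph{On minimal maps of 2-manifolds}, Ergodic Theory Dynam. Systems \textbf{25} (2005), 41--57.

\bibitem{BK} J. P. Boro\'nski and G. Kozlowski, \emph{On minimal manifolds}, Proc. Amer. Math. Soc. \textbf{149} (2021), 2669--2672.

\bibitem{FH} A. Fathi and M. R. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque \textbf{49} (1977), 37--59.

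\bibitem{Fr} J. Franks, \emph{Anosov diffeomorphisms}, Global Analysis, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 61--93.

\bibitem{Fu} H. Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. \textbf{83} (1961), 573--601.

\bibitem{GW} S. Glasner and B. Weiss, \emph{On the construction of minimal skew products}, Israel J. Math. \textbf{34} (1979), 321--336.

\bibitem{He} M. R. Herman, \emph{Construction d'un diff\'eomorphisme minimal d'entropie topologique non nulle}, Ergodic Theory Dynam. Systems \textbf{1} (1981), 65--76.

\bibitem{KST} S. Kolyada, L. Snoha and S. Trofimchuk, \emph{Noninvertible minimal maps}, Fund. Math. \textbf{168} (2001), 141--163.

\bibitem{Mn} R. Ma\~n\'e, \emph{Expansive homeomorphisms and topological dimension}, Trans. Amer. Math. Soc. \textbf{252} (1979), 313--319.

\bibitem{Ma} A. Manning, \emph{Topological entropy and the first homology group}, Dynamical Systems, Warwick 1974, Lecture Notes in Math. \textbf{468}, Springer, 1975, 185--190.

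\bibitem{Re} M. Rees, \emph{A minimal positive entropy homeomorphism of the 2-torus}, J. London Math. Soc. (2) \textbf{23} (1981), 537--550.

\bibitem{SU} N. M. dos Santos and R. Urz\'ua-Luz, \emph{Minimal homeomorphisms on low-dimension tori}, Ergodic Theory Dynam. Systems \textbf{29} (2009); arXiv:0711.0979.

\bibitem{ST} J. \v Sotola and S. Trofimchuk, \emph{Construction of minimal non-invertible skew-product maps on 2-manifolds}, Proc. Amer. Math. Soc. \textbf{144} (2016), 723--732.

\bibitem{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987), 285--300.

\end{thebibliography}

\end{document}
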